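\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\vp{\varphi}
\def\eps{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title{Matrix regularizing effects of Wigner perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H=A+V$, where $A$ is an arbitrary Hermitian matrix and $V$ is a Wigner matrix. Suppose that the diagonal entries of $V$ have bounded density and finite variance, and that the other entries are non-degenerate, possibly discrete. We show that the density of states of $H$ and the norms of $H^{-1}$ obey the optimal bounds known for Gaussian $V$, uniformly in $A$. This proves a conjecture of Farrell and Vershynin under a second moment assumption on the diagonal. Without a moment assumption the conjecture is false. For ensembles whose log-density satisfies a one-sided Hessian bound we also obtain the fixed vector estimate, and level repulsion with the optimal exponent.
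\end{abstract}

\section{Introduction}

Random noise keeps the eigenvalues of a Hermitian matrix from concentrating near any given point. Consider
\begin{equation}\label{eq:H}
H=A+V,\qquad V=N^{-1/2}W,
\end{equation}
where $A$ is a deterministic $N\times N$ Hermitian matrix and $W$ is a random Hermitian matrix whose entries on and above the diagonal are independent. Let $\cN(I)$ be the number of eigenvalues of $H$ in an interval $I$. If the diagonal entries of $W$ have densities bounded by $K$, Wegner's estimate \cite{W} gives
\begin{equation}\label{eq:wegner}
\E\,\cN(I)\le K N^{3/2}|I| .
\end{equation}
This makes no use of the off-diagonal entries. For $V$ drawn from the GOE or the GUE, Aizenman, Peled, Schenker, Shamis and Sodin \cite[Theorem 1]{APSSS} gained a factor $\sqrt N$. They proved, uniformly in $A$, in unit vectors $\vp$ and in $t\ge1$, the optimal bounds
\begin{align}
\P\{\|H^{-1}\vp\|\ge t\sqrt N\}&\le C/t, \label{eq:vec}\\
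\P\{\|H^{-1}\|_{\op}\ge tN\}\le \P\{\|H^{-1}\|_{\F}\ge tN\}&\le C/t, \label{eq:frob}\\
\E\,\cN(I)&\le CN|I|. \label{eq:dos}
\end{align}
Here $\|\cdot\|_{\op}$ and $\|\cdot\|_{\F}$ are the operator and Frobenius norms. They expected such bounds to hold for Wigner matrices with regular entries, and suggested bounded densities as a hypothesis \cite[\S7]{APSSS}. Earlier, Farrell and Vershynin \cite{FV} had conjectured that bounded densities alone give $\|H^{-1}\|_{\op}=O(N)$ with high probability, in the normalization \eqref{eq:H}.

Our main result needs regularity only on the diagonal. For a parameter $K\ge1$ we assume:
\begin{itemize}
\item[(D)] each $W_{jj}$ has a density bounded by $K$, and variance at most $K$;
\item[(O)] for $j<k$, $\P\{|W_{jk}-W_{jk}'|\ge 1/K\}\ge 1/K$, where $W'_{jk}$ is an independent copy of $W_{jk}$.
\end{itemize}
The entries may be real or complex, and need not be centered or identically distributed. Any fixed non-constant law satisfies (O) for some $K$.

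\begin{thm}\label{thm:main}
Under \textup{(D)} and \textup{(O)}, the following hold with a constant $C$ that depends only on $K$.
\begin{enumerate}
\item (Mean density of states) For every interval $I$, $\ \E\,\cN(I)\le CN|I|$.
\item (Frobenius and operator norms) For every $t\ge1$,
\[ \P\{\|H^{-1}\|_{\op}\ge tN\}\le \P\{\|H^{-1}\|_{\F}\ge tN\}\le C/t .\]
\item (Vectors, on average) For every orthonormal basis $(\vp_a)$ and every $t\ge1$,
\[ \frac1N\sum_{a=1}^N\P\{\|H^{-1}\vp_a\|\ge t\sqrt N\}\le C/t .\]
\end{enumerate}
\end{thm}

The variance assumption cannot be omitted, nor replaced by a lower moment. Without it, \eqref{eq:wegner} is the best possible bound. In particular, the conjecture of \cite{FV} is false in the generality in which it was stated.

\begin{thm}\label{thm:sharp}\hfill
\begin{enumerate}
\item For every $N\ge2$ and $t\ge1$ there are a scalar matrix $A$ and a real symmetric $W$, whose independent entries have densities bounded by $1$, such that
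\[ \P\{\|H^{-1}\|_{\op}\ge tN^{3/2}\}\ge \frac1{2et}. \]
\item For $\alpha\in\{1,2\}$ there is an even density $f\le1$, with finite moments of all orders $p<\alpha$, that has the following property. Let $A=0$ and let the $W_{jj}$ have density $f$. Let the off-diagonal entries be arbitrary if $\alpha=1$, and random signs if $\alpha=2$. Then for every $N$,
\[ \sup_I\, |I|^{-1}\E\,\cN(I)=\|f\|_\infty N^{3/2}. \]
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} gives \eqref{eq:vec} only on average, and under (D) and (O) the bound can fail for an individual vector (Section~\ref{sec:disc}). We recover \eqref{eq:vec} under a smoothness assumption that does not require independence. Let $V$ be real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), and take $A$ and $\vp$ over the same field. Assume:
\begin{itemize}
\item[(S)] $V$ has a density $e^{-U}$ on the matrices of its symmetry class, where $U\in C^2$ and $\frac{d^2}{ds^2}U(V+sM)\le KN\|M\|_{\F}^2$ for all $V,M,s$.
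\end{itemize}
The GOE and the GUE satisfy (S). So do Wigner matrices with logistic, Student or Cauchy entries.

\begin{thm}\label{thm:smooth}
Under \textup{(S)}, all three bounds \eqref{eq:vec}, \eqref{eq:frob} and \eqref{eq:dos} hold for $H=A+V$, with $C=C_*\sqrt K$ and $C_*$ absolute.
\end{thm}

For Gaussian $V$, \cite[Theorem 2]{APSSS} gives $\P\{\cN(I)\ge k\}\le (CN|I|)^k/k!$. Its authors anticipated that the true exponent is $k(k+1)/2$ for the GOE and $k^2$ for the GUE. We confirm this in the whole class (S).

\begin{thm}\label{thm:rep}
Under \textup{(S)}, for every $A$, every interval $I$ and $1\le k\le N$,
\[ \P\{\cN(I)\ge k\}\le\Big(\frac{C_*\sqrt K\,N|I|}{k}\Big)^{k+\beta k(k-1)/2},\]
with an absolute constant $C_*$.
\end{thm}

The proof of Theorem~\ref{thm:main} cannot use rotation invariance. Instead we integrate by parts in all the diagonal entries at once, which costs only $\sqrt N$. Since the densities may be rough, this is done in the central quantiles of each entry, and a Schur complement on a random set of sites removes the other quantiles. The off-diagonal entries enter only through a lower bound on positive quadratic forms.

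\paragraph{Applications}
Theorem~\ref{thm:main} covers symmetric $\pm1$ noise whose diagonal is replaced by continuous variables. With a discrete diagonal no bound uniform in $A$ is possible \cite[\S7]{APSSS}. The theorem also extends to sums $H=A+\bigoplus_b N_b^{-1/2}W_b$ of independent blocks of sizes $N_b$ satisfying (D) and (O): apply \eqref{eq:goal} below to the Schur complement on each block. This gives $\E\,\cN(I)\le C|I|\sum_bN_b$, a non-Gaussian version of the Wegner estimate of \cite{PSSS} for orbital models and band matrices.

\paragraph{Relation with previous results}
For bounded densities and arbitrary $A$, \cite{FV} proves $\|H^{-1}\|_{\op}=O(N^{5/2})$. The best bound we know of in that generality is $O(N^{3/2})$, from \eqref{eq:wegner}. The Gaussian case was also studied by Bourgain \cite{B}.

For scalar $A$ and smooth, rapidly decaying entry laws, Erd\H{o}s, Schlein and Yau \cite{ESY} proved \eqref{eq:dos} and optimal level repulsion in the bulk; see also \cite{MS}. Least singular value bounds that allow discrete entries were proved by Vershynin \cite{V} and by Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS}. They carry an additive error and are not uniform in the shift. Nguyen \cite{N} obtained overcrowding estimates that persist under deformation. For non-symmetric matrices, Tikhomirov \cite{T} proved the analogue of \eqref{eq:frob} when the three-dimensional marginals of the rows have densities with fast polynomial decay.

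Several tools below are borrowed. Counting eigenvalues through the imaginary part of a Schur complement is the method of \cite{ESY}. Lemma~\ref{lem:small} follows the Fourier and Brascamp--Lieb approach of Rudelson and Vershynin \cite{RV}. The proofs of Theorems~\ref{thm:smooth} and~\ref{thm:rep} follow the conditioning scheme of \cite{APSSS}, including the random test vector of \cite{SST}. The Fourier analysis of \cite{APSSS} is replaced there by a standard Bochner-type identity.

\section{Bound on the density of states}\label{sec:dos}

In this section and in Section~\ref{sec:apriori}, the constants $c,C$ depend only on $K$. We multiply $H$ by $\sqrt N$ and move the means of the diagonal entries into $A$. Thus $H=A+W$, the variable $v_j=W_{jj}$ is centered with density $f_j\le K$, and the claim becomes $\E\,\cN(I)\le C\sqrt N|I|$. Almost surely all principal submatrices of $H$ are invertible.

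\medskip\noindent{\bf Resolvent identities.}
Let $H^{(j)}$ be $H$ with row and column $j$ removed, and let $X_j$ be column $j$ of $H$ without its diagonal entry. For $t\ge0$ put
\[ Y_j(t)=(H^{(j)}-it)^{-1}X_j,\quad y_j(t)=\sqrt{1+\|Y_j(t)\|^2},\quad Z_j(t)=it-A_{jj}+X_j^*Y_j(t). \]
We omit the argument when $t=0$. These quantities do not depend on $v_j$, and $y_j(t)$ is non-increasing in $t$. For $t>0$ let
\[ G(t)=(H-it)^{-1},\qquad P(t)=t\im G(t)=t^2(H^2+t^2)^{-1}, \]
and define $P^{(j)}(t)$ in the same way from $H^{(j)}$. The matrix $P(t)$ increases with $t$ and lies between $0$ and $1$. By the Schur complement formula,
\begin{equation}\label{eq:schur}
G_{jj}(t)=\frac1{v_j-Z_j(t)},\qquad \im Z_j(t)=t\,y_j(t)^2,\qquad P_{jj}(t)=\frac{t^2y_j(t)^2}{|v_j-Z_j(t)|^2}.
\end{equation}
For $0\le s\le t$, the resolvent identity and the Cauchy--Schwarz inequality give the first of the following bounds, and the second then follows from \eqref{eq:schur}:
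\begin{equation}\label{eq:move}
|Z_j(t)-Z_j(s)|\le t\,y_j(s)y_j(t),\qquad
P_{jj}(t)^{-1/2}\le\frac{|v_j-Z_j(s)|}{t\,y_j(t)}+y_j(s).
\end{equation}
The difference between $G(t)$ and $(H^{(j)}-it)^{-1}\oplus0$ is $Ge_je_j^*G/G_{jj}$. Its trace norm is $\im G_{jj}/(t|G_{jj}|)\le1/t$. Hence, in trace norm,
\begin{equation}\label{eq:minor}
\|P(t)-P^{(j)}(t)\oplus0\|_1\le1 .
\end{equation}
In particular, changing one diagonal entry changes $\Tr P(t)$ by at most $2$.

\medskip\noindent{\bf Spectral averaging.}
Write $Z_j^E$ for $Z_j$ computed from $A-E$ in place of $A$. This is a rational function of $E$, with derivative at least $1$ away from its poles. The spectral measure of $H$ at $e_j$ consists of an atom of mass $1/\partial_EZ_j^E$ at each solution of $Z_j^E=v_j$. Integrating over $v_j$ and changing variables gives
\begin{equation}\label{eq:avg}
\E\,\cN(I)=\int_I\sum_j\E f_j(Z_j^E)\,dE .
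\end{equation}
Since $A$ is arbitrary, it is enough to prove
\begin{equation}\label{eq:goal}
\E\sum_jf_j(Z_j)\le C\sqrt N .
\end{equation}

\medskip\noindent{\bf Removing the extreme quantiles.}
Let $\omega(u)=4\cos^2(2\pi u)$ on $[\frac14,\frac34]$ and $\omega=0$ elsewhere. This is a $C^1$ probability density. With $\Phi_j$ the distribution function of $v_j$, set
\[ \tau_j=\omega\circ\Phi_j,\qquad g_j=\tau_jf_j,\qquad \xi_j=-(\omega'/\omega)\circ\Phi_j, \]
where $\xi_j=0$ if $\tau_j=0$. Then $g_j$ is a probability density and $\tau_j$ is Lipschitz. By Chebyshev's inequality $\tau_j$ is supported in $[-R,R]$, where $R=2\sqrt K$. Moreover,
\begin{equation}\label{eq:tau}
\tau_j\le4,\quad g_j\le K\tau_j,\quad \tau_j'=-\xi_jg_j,\quad \int\xi_jg_j=0,\quad\int\xi_j^2g_j=16\pi^2 .
\end{equation}

Given $W$, place each $j$ independently in a set $J$ with probability $\tau_j(v_j)/4$. The event $j\in J$ has probability $1/4$ and is \emph{independent of $Z_j$}. Therefore
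\[ \E\sum_jf_j(Z_j)=4\,\E\sum_{j\in J}f_j(Z_j). \]
Condition on $J$ and on the entries of $W$ outside $J\times J$. The Schur complement of $H$ onto $J$ has the form $A'+W_{JJ}$, with $A'$ now deterministic. Its inverse is the $J\times J$ block of $H^{-1}$, so it has the same $Z_j$ as $H$ for $j\in J$. The entries of $W_{JJ}$ are still independent, the off-diagonal ones keep their laws, and $v_j$ has density $g_j$.

It thus suffices to prove \eqref{eq:goal} in the following \emph{reduced setting}: $v_j$ has density $g_j$, so that $|v_j|\le R$, while the $f_j$ are kept as test functions. We work in this setting from now on. We may assume that $N$ is large in terms of $K$, because $f_j\le K$.

\medskip\noindent{\bf A priori estimates.}
Put $\eta=N^{-1/2}$ and
\begin{gather*}
\Gamma=\Tr P(\eta),\qquad L(t)=\sum_k\int_{-R}^R\im\frac1{x-Z_k(t)}\,dx,\\
\cS=\{j:\ |Z_j(\eta)|\le N^{1/24},\ y_j(\eta)\le N^{1/4}\}.
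\end{gather*}
The next lemma contains all that we need from the off-diagonal entries. It is proved in Section~\ref{sec:apriori}.

\begin{lemma}\label{lem:apriori}
We have $\E\,\Gamma^4\le C$. Moreover, there are constants $C_0,c_1>0$ and an event $\Omega$, with $\P(\Omega^c)\le N^{-10}$, on which the following hold with $r=C_0\log N$.
\begin{enumerate}
\item[(a)] $\Gamma<r$. If $\Tr P(t)\ge r$, then $t^2\|Y_j(t)\|^2\ge c_1r$ for all $j$.
\item[(b)] $|\cS|\le C\sqrt N$.
\item[(c)] $L(\eta)\le C(1+\Gamma)\sqrt N$, and $L(t)\le C(r+\Tr P(t))/t$ for all $t>0$.
\end{enumerate}
\end{lemma}

\noindent{\bf Integration by parts.}
Define a random scale and random weights by
\[ T=\min\{t\ge\eta:\Tr P(t)\ge r\},\qquad \theta_j=P_{jj}(\eta)+\frac1rP_{jj}(T). \]
Since $\Tr P(T)=\max(r,\Gamma)$, we have $\sum_j\theta_j\le1+2\Gamma$. Let $h_j(x)=(1+x^2)f_j(x)$. Then $\|h_j\|_1\le1+K$, by the variance assumption.

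\begin{lemma}\label{lem:ibp}
$\displaystyle \E\sum_j\theta_j\,h_j(Z_j)\,\|Y_j\|^2\le C\sqrt N$.
\end{lemma}

\begin{proof}
Write $\partial_k=\partial/\partial v_k$, and let $H^{k,x}$ be $H$ with $v_k$ replaced by $x$.

\emph{Derivatives of the weights.} For fixed $t$ we have $\partial_kG=-Ge_ke_k^*G$, so $\|\partial_kP(t)\|_1\le\im G_{kk}(t)$. By the implicit function theorem, $T$ is locally Lipschitz in $v_k$. Where $T>\eta$ the trace of $P(T)$ is constant. There the semidefinite matrix $P'(T)\,\partial_kT$ has trace $-\Tr(\partial_kP)(T)$, and hence trace norm at most $\im G_{kk}(T)$. Where $T=\eta$ we have $\partial_kT=0$ almost everywhere. Thus, almost everywhere,
\begin{equation}\label{eq:dtheta}
\sum_j|\partial_k\theta_j|\le\im G_{kk}(\eta)+\frac2r\im G_{kk}(T).
\end{equation}

\emph{A test function.} Let $n(\cdot)$ count positive eigenvalues. Take a non-decreasing $C^1$ function $\chi$ that equals $0$ on $(-\infty,-\eta]$, equals $1$ on $[\eta,\infty)$, and has $\chi'\le1/\eta$. Set
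\[ F_j=\int h_j(x)\,n(H^{j,x})\,dx-\|h_j\|_1\Tr\chi(H). \]
Interlacing gives $|n(H^{j,x})-n(H)|\le1$. Also $|n(H)-\Tr\chi(H)|\le\cN([-\eta,\eta])\le2\Gamma$. Therefore $|F_j|\le C(1+\Gamma)$.

The first term of $F_j$ is non-decreasing in every $v_k$. Whenever $H^{(j)}$ is invertible, it equals
\[ \|h_j\|_1\,n(H^{(j)})+\int_{Z_j}^\infty h_j(x)\,dx. \]
As a function of $v_k$, $Z_j$ is constant or fractional linear, with $\partial_kZ_j=-|Y_{jk}|^2$. Here $Y_{jk}$ is the $k$-th coordinate of $Y_j$, and $Y_{jj}=0$. For the second term, $\partial_k\Tr\chi(H)=\chi'(H)_{kk}\le2\im G_{kk}(\eta)$. So, as measures in the variable $v_k$,
\[ dF_j\ge\big(h_j(Z_j)|Y_{jk}|^2-C\im G_{kk}(\eta)\big)\,dv_k . \]
Integrate this against the non-negative, compactly supported Lipschitz function $\tau_k\theta_j$, and integrate by parts. With $\E_k$ the expectation over $v_k$ alone, \eqref{eq:tau} gives
\begin{multline}\label{eq:ibp}
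\frac1K\,\E_k\big[\theta_jh_j(Z_j)|Y_{jk}|^2\big]\le\E_k\big[\xi_k(v_k)\,\theta_jF_j\big]\\
+C\int_{-R}^R\big(|F_j|\,|\partial_k\theta_j|+\theta_j\im G_{kk}(\eta)\big)\Big|_{H^{k,x}}\,dx .
\end{multline}

\emph{Summation.} Sum \eqref{eq:ibp} over $j,k$ and take expectations. The variables $\xi_k(v_k)$ are independent and centered, so the first term contributes at most
\[ C\,\E\Big[\Big|\sum_k\xi_k(v_k)\Big|\,(1+\Gamma)^2\Big]\le C\sqrt N\,\big(\E(1+\Gamma)^4\big)^{1/2}\le C\sqrt N. \]

For the integral we pass from $H^{k,x}$ back to $H$. First, $\Gamma(H^{k,x})\le\Gamma(H)+2$. Next, suppose that $T=T(H^{k,x})>\eta$, and choose $t=2^l\eta$ with $t\le T<2t$. Then $\im G_{kk}(T)\le2\im G_{kk}(t)$, and by \eqref{eq:minor} $t$ belongs to
\[ \mathcal D=\{t=2^l\eta:\ l\ge0,\ \Tr P(t)\le r+2\}, \]
where $P$ is now computed from $H$. By \eqref{eq:schur} and \eqref{eq:dtheta}, the sum of the integrals is at most
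\[ C(1+\Gamma)\Big(L(\eta)+\frac1r\sum_{t\in\mathcal D}L(t)\Big). \]
On $\Omega$ this is at most $C(1+\Gamma)^2\sqrt N$, by Lemma~\ref{lem:apriori}(c). Off $\Omega$ it is at most $CN^{5/2}$, because $L(t)\le2RN/t$ and $\Gamma\le N$. Its expectation is therefore at most $C\sqrt N$.
\end{proof}

\noindent{\bf Proof of \eqref{eq:goal}.}
We show that on $\Omega$ the factor $\theta_j(1+Z_j^2)\|Y_j\|^2$ is bounded below for all but $C(1+\Gamma)\sqrt N$ sites. Let $m_j=(1+Z_j^2)^{1/2}$, so that $|v_j-Z_j|\le Cm_j$.

On $\Omega$, Lemma~\ref{lem:apriori}(a) gives $r/T^2\le\|Y_j\|^2/c_1$. Apply \eqref{eq:move} with $s=0$, first at $t=T$ and then at $t=\eta$. For a constant $C_1$ we obtain
\begin{equation}\label{eq:theta}
\frac1{\theta_j}\le C_1m_j^2\|Y_j\|^2+2r\,y_j^2,\qquad
\frac1{\theta_j}\le \frac{C_1Nm_j^2}{y_j(\eta)^2}+2y_j^2 .
\end{equation}
Call $j$ \emph{exceptional} if $1/\theta_j\ge(2C_1+8)\,m_j^2\|Y_j\|^2$. For such $j$, the first bound in \eqref{eq:theta} yields $1/\theta_j\le4r\,y_j^2$. There are two cases.

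If $y_j^2\le\sqrt N/r$, then $\theta_j\ge1/(4\sqrt N)$. There are at most $4(1+2\Gamma)\sqrt N$ such sites.

Otherwise $\|Y_j\|^2\ge y_j^2/2$, and so $1/\theta_j\ge(C_1+4)\,m_j^2y_j^2$. Comparison with $1/\theta_j\le4r\,y_j^2$ gives $m_j^2\le r$. Comparison with the second bound in \eqref{eq:theta} gives $y_j\,y_j(\eta)\le\sqrt N$. Hence $y_j(\eta)\le N^{1/4}$ and, by \eqref{eq:move}, $|Z_j(\eta)|\le\sqrt r+1$. Thus $j\in\cS$, and there are at most $C\sqrt N$ such sites.

For exceptional $j$, and off $\Omega$, we use $f_j\le K$. For all other $j$ we have $f_j(Z_j)\le C\theta_jh_j(Z_j)\|Y_j\|^2$. Lemmas~\ref{lem:apriori} and~\ref{lem:ibp} now give \eqref{eq:goal}, and with it part 1 of Theorem~\ref{thm:main}. \qed

\section{Frobenius norm bound}\label{sec:frob}

We return to the normalization \eqref{eq:H}. Let $\lambda_k$ be the eigenvalues of $H$, and let $\eps=1/(tN)$. The bound \eqref{eq:dos} implies
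\[ \E\min\big(1,\eps^2\|H^{-1}\|_{\F}^2\big)\le\E\sum_k\min\Big(1,\frac{\eps^2}{\lambda_k^2}\Big)\le CN\int_\R\min\Big(1,\frac{\eps^2}{x^2}\Big)dx=\frac{4C}t . \]
The left side is at least $\P\{\|H^{-1}\|_{\F}\ge tN\}$, which proves part 2 of Theorem~\ref{thm:main}. Since $\sum_a\|H^{-1}\vp_a\|^2=\|H^{-1}\|_{\F}^2$, the fraction of indices $a$ with $\|H^{-1}\vp_a\|\ge t\sqrt N$ is at most $\min(1,\eps^2\|H^{-1}\|_{\F}^2)$. This proves part 3. \qed

\section{Fixed vector bound}\label{sec:vec}

In this section and in Sections~\ref{sec:rep} and~\ref{sec:ratio}, all constants are absolute. Call a density on $\R^n$ \emph{log-smooth} if it has the form $e^{-U}$ with $U\in C^2$ and $\nabla^2U\le1$. Conditioning on an affine subspace preserves this property. Taylor's formula gives
\[ 1\ge e^{-U(x)}\int e^{-\nabla U(x)\cdot z-\|z\|^2/2}\,dz\ge(2\pi)^{n/2}e^{-U(x)}, \]
so a log-smooth density is bounded by $1$. Its marginals are averages of log-smooth conditional densities, so they are bounded by $1$ as well.

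The following extension of \cite[Lemma 2.1]{APSSS} is proved in Section~\ref{sec:ratio}.

\begin{lemma}\label{lem:ratio}
Let $(h,X)$ have a log-smooth density on $\R\times\R^n$ or $\R\times\C^n$. Let $Q$ be a deterministic real symmetric or Hermitian matrix, respectively. Then for all $\eps>0$,
\[ \P\{|h-X^*QX|\le\eps(1+\|QX\|)\}\le C\eps . \]
\end{lemma}

Assume (S) and multiply $H$ by $\sqrt{2KN}$. Then $H$ has a density $e^{-U}$ with
\begin{equation}\label{eq:class}
\frac{d^2}{ds^2}U(H+sM)\le\frac12\|M\|_{\F}^2 .
\end{equation}
This condition is preserved by translations and by orthogonal (respectively unitary) conjugations, so we may take $\vp=e_1$. Write
\begin{equation}\label{eq:block}
H=\begin{pmatrix}h&X^*\\X&H'\end{pmatrix}.
\end{equation}
Given $H'$, the pair $(h,X)$ has a log-smooth density. With $Q=(H')^{-1}$,
\[ \|H^{-1}e_1\|=\frac{\sqrt{1+\|QX\|^2}}{|h-X^*QX|}. \]
Lemma~\ref{lem:ratio} gives $\P\{\|H^{-1}e_1\|\ge s\}\le C/s$, which is \eqref{eq:vec} after undoing the scaling.

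The spectrum of $H$ is almost surely simple. Hence \eqref{eq:dos} follows from the case $k=1$ of Theorem~\ref{thm:rep} by subdividing $I$, and \eqref{eq:frob} then follows as in Section~\ref{sec:frob}. This proves Theorem~\ref{thm:smooth}. \qed

\section{Level repulsion}\label{sec:rep}

We prove Theorem~\ref{thm:rep}. Let $p_k(N)$ be the supremum of $\P\{\cN([-\eps,\eps])\ge k\}$ over all $N\times N$ ensembles satisfying \eqref{eq:class}, with $p_0=1$. We will show that
\begin{equation}\label{eq:rec}
p_k(N)\le(C\eps\sqrt N/k)^{\beta(k-1)+1}\,p_{k-1}(N-1).
\end{equation}
Iterating this proves the theorem. Indeed, the exponents add up to $k+\beta k(k-1)/2\ge k^2/2$, and $\prod_{j\le k}(k/j)^{\beta(j-1)+1}\le\prod_{j\le k}(k/j)^{2j}\le e^{k^2}$.

Let $\Pi$ be the spectral projection of $H$ on $[-\eps,\eps]$. By \cite[Lemma 3.1]{APSSS} and its complex version there, a uniformly random unit vector $\vp$ satisfies $\|\Pi\vp\|\ge\|\Pi\|_{\F}/(10\sqrt N)$ with probability at least $1/2$. At the cost of a factor $2$, it is therefore enough to bound the probability of
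\[ \operatorname{rank}\Pi\ge k,\qquad \|\Pi e_1\|\ge\tfrac1{10}\sqrt{k/N}. \]
On this event, in the notation \eqref{eq:block}, $H'$ has at least $k-1$ eigenvalues in $[-\eps,\eps]$. That has probability at most $p_{k-1}(N-1)$, since $H'$ satisfies \eqref{eq:class} conditionally on $(h,X)$. We now condition on such an $H'$.

Put $u=\Pi e_1/\|\Pi e_1\|^2=(1,z)$ and $\sigma=10\eps\sqrt{N/k}$. Then
\[ Hu=(h+X^*z,\ X+H'z),\qquad \|Hu\|\le\eps\|u\|\le\sigma . \]
Use the subscript $1$ for components in the spectral subspace $\mathcal E$ of $H'$ for $[-4\eps,4\eps]$, and the subscript $2$ for components in $\mathcal E^\perp$. We have $\|X_1\|\le\sigma+4\eps\|z\|\le5\sigma$.

If $\dim\mathcal E\ge k$, project $X_1$ onto a $k$-dimensional subspace of $\mathcal E$. The density of the projection is at most $1$, so the conditional probability is at most
\[ \min\big(1,(C\sigma/\sqrt k)^{\beta k}\big)\le(C\sigma/\sqrt k)^{\beta(k-1)+1}. \]

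Suppose now that $\dim\mathcal E=k-1$. By interlacing, $\operatorname{rank}\Pi=k$. The vectors $x$ with $(0,x)\in\operatorname{ran}\Pi$ form a space of dimension $k-1$. They are orthogonal to $z$, and they satisfy $4\eps\|x_2\|\le\|H'x\|\le\eps\|x\|$, whence $\|x_2\|\le\|x_1\|$. So $x\mapsto x_1$ maps this space onto $\mathcal E$. Choosing $x$ with $x_1=z_1$ gives $\|z_1\|^2\le\|x_2\|\|z_2\|$, and hence $\|z_1\|\le\|z_2\|$.

Let $Q$ be the inverse of $H'$ on $\mathcal E^\perp$, and let $w=(X+H'z)_2$. Then $z_2=Qw-QX_2$ and $\|Qw\|\le\|u\|/4$. From $\|u\|\le1+2\|z_2\|$ we get $\|u\|\le2+4\|QX_2\|$. Consequently
\[ |h-X_2^*QX_2|=|(h+X^*z)-X_1^*z_1-X_2^*Qw|\le21\sigma\,(1+\|QX_2\|). \]
Given $X_1$, this has probability at most $C\sigma$, by Lemma~\ref{lem:ratio}. The event $\|X_1\|\le5\sigma$ has probability at most $(C\sigma/\sqrt k)^{\beta(k-1)}$. Since $\sqrt k\le2^k$, both cases give \eqref{eq:rec}. \qed

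\section{Small values of positive quadratic forms}\label{sec:apriori}

This section proves Lemma~\ref{lem:apriori}. We use the Gaussian form of the Brascamp--Lieb inequality \cite[Theorem 1(i)]{CDP}. Suppose that $\zeta_1,\dots,\zeta_n$ are centered, jointly Gaussian vectors whose joint covariance is at most the block diagonal matrix with blocks $p_k\operatorname{Cov}(\zeta_k)$. Then, for measurable $\phi_k\ge0$,
\begin{equation}\label{eq:BL}
\E\prod_k\phi_k(\zeta_k)\le\prod_k\big(\E\,\phi_k(\zeta_k)^{p_k}\big)^{1/p_k}.
\end{equation}

\begin{lemma}\label{lem:small}
Let $X\in\C^n$ have independent coordinates, each satisfying the inequality in \textup{(O)}. Let $0\le B\le1$ be a deterministic Hermitian matrix, and let $0<\eps\le1$. Then, with $c_0=c_0(K)>0$,
\[ \E\,e^{-X^*BX/\eps}\le\prod_k\Big(\frac{\max(\eps,B_{kk})}{e}\Big)^{c_0B_{kk}} . \]
\end{lemma}

\begin{proof}
Let $\zeta$ be a circular complex Gaussian vector with $\E\zeta\zeta^*=B$. Then $e^{-X^*BX/\eps}=\E_\zeta\exp(2i\re(\zeta^*X)/\sqrt\eps)$. So the left side is at most $\E\prod_k\phi_k(\zeta_k)$, where $\phi_k(w)=|\E\exp(2i\re(\bar wX_k)/\sqrt\eps)|$.

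Discard the indices with $B_{kk}=0$. Since $B\le1$, \eqref{eq:BL} applies with $p_k=1/B_{kk}$. Fix $k$, and write $b=B_{kk}$ and $a=\max(\eps,b)$. It remains to show that $\E\,\phi_k(\zeta_k)^{1/b}\le(a/e)^{c_0}$.

Let $\tilde X=X_k-X_k'$, with $X'_k$ an independent copy. We have
\[ \phi_k(w)\le e^{-(1-\phi_k(w)^2)/2}=\exp\big(-\E\sin^2(\re(\bar w\tilde X)/\sqrt\eps)\big). \]
Restrict the last expectation to $|\tilde X|\ge1/K$ and apply Jensen's inequality. This gives
\[ \E\,\phi_k(\zeta_k)^{1/b}\le\sup_s\E\exp\Big(-\frac{\sin^2(s\gamma)}{Kb}\Big), \]
where $\gamma$ is a standard real Gaussian and the supremum is over $s\ge\sqrt{b/2\eps}/K$. The density of $s\gamma$ modulo $\pi$ is at most $C(1+1/s)$. Hence $\P\{|\sin s\gamma|\le u\sqrt b\}\le Cu\sqrt a$ for all $u>0$. The supremum is therefore at most $\min(1-c,C\sqrt a)$. This is at most $(a/e)^{c_0}$ for all $a\in(0,1]$ when $c_0$ is small enough.
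\end{proof}

Put $\delta=N^{-1/6}$ and
\[ \nu(B)=\sum_k\min\big(B_{kk},(\delta-B_{kk})_+\big). \]
This functional is $1$-Lipschitz in trace norm. Diagonal entries up to $\delta/2$ are counted in full, and entries above $\delta$ are not counted. Lemma~\ref{lem:small} and Markov's inequality give
\begin{align}
\P\{X^*BX\le\tfrac12c_0\Tr B\}&\le e^{-c_0\Tr B/2},\label{eq:sb1}\\
\P\{X^*BX\le\eps\}&\le e\,(\eps/e)^{c_0\nu(B)}\qquad(\delta\le\eps\le1).\label{eq:sb2}
\end{align}
We apply these, conditionally on $H^{(j)}$, to
\[ q_j(t)=X_j^*P^{(j)}(t)X_j=t^2\|Y_j(t)\|^2, \]
which is non-decreasing in $t$.

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
Let $t_1=N^{-1/3}$, $c_1=c_0/4$ and $r=C_0\log N$, and let $r_0$ be a constant. Define $\Omega$ as the event that, for all $j$ and all $t>0$,
\begin{equation}\label{eq:Omega}
\Tr P(t)\ge r\ \Rightarrow\ q_j(t)\ge c_1r,\qquad\quad
\nu(P(t_1))\ge r_0\ \Rightarrow\ q_j(t_1)>\delta .
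\end{equation}
By \eqref{eq:minor} and monotonicity, the first implication needs \eqref{eq:sb1} only at the scale where $\Tr P^{(j)}(t)=r-1$. The second follows from \eqref{eq:minor} and \eqref{eq:sb2}. A union bound over $j$ gives $\P(\Omega^c)\le N^{-10}$ for large $C_0$ and $r_0$. We may assume that $c_1r>1$.

\emph{Part (a).} By \eqref{eq:schur}, $P_{jj}(t)\le y_j(t)^{-2}$. Therefore
\begin{equation}\label{eq:Gamma}
\Gamma\le\sum_j\frac1{1+Nq_j(\eta)} .
\end{equation}
On $\Omega$, the inequality $\Gamma\ge r$ would make every $q_j(\eta)>1$, and then $\Gamma<1$. So $\Gamma<r$. The rest of (a) is contained in \eqref{eq:Omega}.

\emph{A counting bound.} On $\Omega$, for $a,b\ge1$ and $0\le s\le1/b$,
\begin{equation}\label{eq:count}
\#\{j:\ |Z_j(s)|\le a,\ y_j(s)\le b\}\le Cr\,a^2b^2 .
\end{equation}
Indeed, any $j$ in this set has $q_j(1/b)\le1$, so $\Tr P(1/b)<r$ if the set is non-empty. By \eqref{eq:move}, each such $j$ also has $P_{jj}(1/b)\ge c/(ab)^2$.

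\emph{Part (b).} Consider first the $j\in\cS$ with $y_j(t_1)<N^{1/8}$. By \eqref{eq:move} they satisfy $|Z_j(t_1)|\le2N^{1/24}$. By \eqref{eq:count} their number is at most $CrN^{1/3}$.

For the other $j\in\cS$, \eqref{eq:move} gives
\[ P_{jj}(t_1)^{-1/2}\le CN^{1/24+1/3-1/8}+N^{1/4}\le CN^{1/4}. \]
They also satisfy $q_j(t_1)\le t_1^2\sqrt N=\delta$. If there is any such $j$, then \eqref{eq:Omega} gives $\nu(P(t_1))<r_0$ and $\Tr P(t_1)<r$. So at most $Cr_0\sqrt N$ of them have $P_{jj}(t_1)\le\delta/2$, and at most $2r/\delta$ have $P_{jj}(t_1)>\delta/2$. This proves (b).

\emph{Part (c).} If $Z_k(t)$ is at distance at least $1$ from $[-R,R]$, the $k$-th term of $L(t)$ is at most $C\im G_{kk}(t)$. These terms sum to at most $C\Tr P(t)/t$.

Every other term is at most $\pi$, and has $|Z_k(t)|\le R+1$ and $y_k(t)^2<1/t$. In particular $t<1$. By \eqref{eq:count} with $s=t$ and $b=t^{-1/2}$, there are at most $Cr/t$ such $k$. When $t=\eta$ they belong to $\cS$, so (b) gives the sharper bound on $L(\eta)$.

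\emph{The fourth moment.} Let $\mathcal L$ be the event that $P_{jj}(\eta)\le\delta/2$ for all $j$. If $P_{jj}(\eta)>\delta/2$, then \eqref{eq:schur} gives
\[ y_j(\eta)^2\le2/\delta,\qquad|v_j-Z_j(\eta)|\le2\eta/\delta,\qquad |Z_j(\eta)|\le R+1. \]
The first and third conditions do not involve $v_j$. The second has probability at most $C\eta/\delta$ given the other entries. Summing over $j$ and using \eqref{eq:count} on $\Omega$, we obtain
\[ \P(\mathcal L^c)\le C(\eta/\delta)(r/\delta+N^{-9})\le CrN^{-1/6}. \]

On $\mathcal L\cap\{\Gamma\ge k\}$, with $k\ge2$, we have $\nu(P^{(j)}(\eta))\ge k-1$ for all $j$. The terms of \eqref{eq:Gamma} with $q_j(\eta)>1$ sum to less than $1$, so the remaining terms sum to at least $1$. Let $\kappa=c_0(k-1)$ and suppose that $\kappa\ge6$. Split the range of $q_j(\eta)$ dyadically and use \eqref{eq:sb2}:
\[ \P(\mathcal L\cap\{\Gamma\ge k\})\le Ne(\delta/e)^\kappa+\sum_{\eps=2^{-l}\in(\delta,1]}\frac{2e}\eps\,(\eps/e)^\kappa\le Ce^{-\kappa}. \]
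It follows that $\E\,\Gamma^4\le C+r^4\,\P(\mathcal L^c)+N^4\,\P(\Omega^c)\le C$.
\end{proof}

\section{Ratio of quadratic forms}\label{sec:ratio}

\begin{proof}[Proof of Lemma~\ref{lem:ratio}]
Identifying $\C^n$ with $\R^{2n}$ reduces the lemma to the real case. The event $|h-X^*QX|\le2\eps$ has probability at most $4\eps$, by conditioning on $X$. After conditioning on $h$, it remains to prove
\[ \P\{|q(x)|\le\eps\|Qx\|\}\le C\eps,\qquad q(x)=x\cdot Qx-a, \]
for log-smooth $x$, real $a$ and $Q\ne0$.

We may take $Q=\operatorname{diag}(\mu_k)$ with $|\mu_1|\ge|\mu_2|\ge\cdots$, where missing eigenvalues are read as $0$. Let $M$ be diagonal with entries $m_k=\operatorname{sgn}(\mu_k)\min(|\mu_k|,|\mu_3|)$. Then
\[ \|Qx\|\le|\mu_1x_1|+|\mu_2x_2|+\|Mx\|, \]
so it suffices to treat each of the three terms that is not identically zero.

For the first two we argue as in \cite[Claim 6.1]{APSSS}. Fix all coordinates except $x_k$. The inequality $|q|\le\eps|\mu_kx_k|$ then has the form $|x_k^2-a'|\le\eps|x_k|$. For $x_k\ne0$ it forces $\big||x_k|-\sqrt{a'_+}\big|\le\eps$, which has probability at most $4\eps$.

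Now let $M\ne0$, so that $m_k^2\le\|M\|_{\F}^2/3$ for all $k$. A real random variable $\xi$ with density at most $1$ satisfies $\E e^{-s\xi^2}\le(1+cs)^{-1/2}$. Apply this to one coordinate at a time, conditionally on the others, and use the concavity of the logarithm:
\[ \E e^{-s\|Mx\|^2}\le\prod_k(1+csm_k^2)^{-1/2}\le(1+cs\|M\|_{\F}^2/3)^{-3/2}. \]
Integrating over $s>0$ gives
\begin{equation}\label{eq:hardy}
\E\big[\|M\|_{\F}^2/\|Mx\|^2\big]\le C .
\end{equation}

For a smooth, compactly supported vector field $\theta$, two integrations by parts give
\[ \E(\operatorname{div}\theta-\theta\cdot\nabla U)^2=\E\big[\theta\cdot(\nabla^2U)\theta+\Tr((D\theta)^2)\big]\le\E\big[\|\theta\|^2+\|D\theta\|_{\F}^2\big]. \]
Hence, for every bounded $C^1$ function $F$,
\begin{equation}\label{eq:bochner}
\E[\theta\cdot\nabla F]\le\|F\|_\infty\big(\E[\|\theta\|^2+\|D\theta\|_{\F}^2]\big)^{1/2}.
\end{equation}
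Take $\kappa>0$ and a smooth cutoff $0\le\psi\le1$ that equals $1$ near the origin. Set
\[ w=\sqrt{\kappa+\|Mx\|^2},\qquad u=\frac q{\eps w},\qquad F=\arctan u,\qquad \theta=\psi(x/\ell)\,\frac{Mx}w . \]
Since $\|D(Mx/w)\|_{\F}\le\|M\|_{\F}/w$, the right side of \eqref{eq:bochner} is at most $C$ for $\ell\ge1$, by \eqref{eq:hardy}. Using $Mx\cdot Qx\ge\|Mx\|^2$ and $\|\nabla w\|\le\|M\|_{\F}$, we get
\[ \frac{Mx}w\cdot\nabla F\ge\frac{2\|Mx\|^2}{\eps w^2(1+u^2)}-\frac{\|M\|_{\F}}w . \]
The last term has bounded expectation, again by \eqref{eq:hardy}. Letting $\ell\to\infty$ and then $\kappa\to0$, Fatou's lemma yields $\P\{|q|\le\eps\|Mx\|\}\le C\eps$.
\end{proof}

\section{Discussion}\label{sec:disc}

\noindent{\bf Sharpness of the estimates.}
The powers of $N$ in Theorems~\ref{thm:main} and~\ref{thm:smooth} are attained by the Gaussian ensembles with $A=0$ \cite[\S7]{APSSS}. So is the exponent in Theorem~\ref{thm:rep}, by the formula for their joint eigenvalue density.

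Condition (O) cannot be dropped, as diagonal $W$ shows. Neither can the density bound in (D): for $A=M(1-e_1e_1^*)$ and $M\to\infty$, one eigenvalue of $H$ converges to $V_{11}$. The role of the variance is the content of Theorem~\ref{thm:sharp}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
1. Let $w=1/(2tN)$ and $M=N+N/w$. Take the off-diagonal entries of $W$ uniform on $[0,1]$, and the diagonal entries uniform on $[0,1-w]\cup[M,M+w]$. With probability $Nw(1-w)^{N-1}\ge1/(2et)$, exactly one diagonal entry $W_{jj}$ lies in $[M,M+w]$. On this event $\|W^{(j)}\|_{\op}\le N$, and the rest of column $j$ satisfies $\|X_j\|^2\le N$. Therefore
\[ |W_{jj}-M-X_j^*(W^{(j)}-M)^{-1}X_j|\le w+\frac N{M-N}=2w . \]
Thus $\|(W-M)^{-1}\|_{\op}\ge tN$, and we take $A=-M/\sqrt N$.

2. Let $w_l=l\,2^{-\alpha l}$, and let $f$ be the uniform density on
\[ \bigcup_{l\ge1}\{x:\ ||x|-2^l|\le w_l\}. \]
This set has finite measure greater than $1$, and $f$ has finite moments of all orders $p<\alpha$. We apply \eqref{eq:avg} to $W$; its derivation used neither moments nor (O). For fixed $N$ and each realization, as $E\to\infty$,
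\[ Z_j^E=E-\|X_j\|^2/E+O(E^{-2}). \]
Let $I_l$ be the interval of length $w_l$ centered at $2^l$ if $\alpha=1$, and at $2^l+(N-1)2^{-l}$ if $\alpha=2$. In the second case $\|X_j\|^2=N-1$. In both cases, uniformly for $E\in I_l$,
\[ |Z_j^E-2^l|\le w_l/2+O(2^{-\alpha l}). \]
So $f(Z_j^E)=\|f\|_\infty$ on $I_l$ for all large $l$. By dominated convergence, the mean number of eigenvalues of $W$ in $I_l$, divided by $|I_l|$, tends to $\|f\|_\infty N$. Rescaling gives the lower bound, and \eqref{eq:wegner} gives the upper bound.
\end{proof}

\noindent{\bf Individual vectors.}
The average in part 3 of Theorem~\ref{thm:main} cannot be removed under its hypotheses. Let the diagonal of $W$ be standard Gaussian and let the entries above it be $\pm i$ with equal probabilities. Take $\vp=N^{-1/2}(1,\dots,1)$ and $A=M(1-\vp\vp^*)$. As $M\to\infty$,
\[ \|H^{-1}\vp\|\to|\vp^*V\vp|^{-1}=N^{3/2}\Big|\sum_jW_{jj}\Big|^{-1}, \]
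which is of order $N$ rather than $\sqrt N$.

\medskip\noindent{\bf What remains open.}
The last example has no evident real counterpart. We have not decided whether \eqref{eq:vec} holds for every fixed vector when $W$ is real symmetric with bounded densities and finite variance. This is the part of the question in \cite{APSSS} that we answer only under (S). We also do not prove a Minami-type bound under (D) and (O). Finally, when the off-diagonal entries also have bounded densities, Theorems~\ref{thm:main} and~\ref{thm:sharp} place the critical moment of the diagonal in $[1,2]$, but do not determine it.

\end{document}
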